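\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\LIN}{\mathrm{LIN}}
\newcommand{\SREF}{\mathrm{SREF}}
\newcommand{\PHP}{\mathrm{PHP}}
\newcommand{\CVP}{\mathrm{GapCVP}}
\newcommand{\LWE}{\mathrm{LWE}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{{\bf Weakly Automating Resolution is Lattice-Hard}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Resolution is not weakly automatizable unless lattice
problems have unexpectedly fast algorithms. If any proof system that
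simulates tree-like Resolution is automatizable, then the closest
vector problem in dimension~$n$ can be approximated within
$O(n^{3/2})$, in the worst case, in deterministic time
$2^{O(n^{2/3}\log n)}$, and Learning with Errors can be solved in time
$2^{O(\sqrt n\log^{3/2}n)}$. This addresses the main problem left open
by Atserias and M\"uller. We also raise the gap in their NP-hardness
theorem to the optimal exponent: for every $\epsilon>0$ it is NP-hard
to tell whether a formula of size~$r$ has a Resolution refutation of
length at most~$r$ or needs length more than $2^{r^{1-\epsilon}}$.
\end{abstract}

\section{Introduction}

An automating algorithm for a refutation system~$P$ takes an
unsatisfiable CNF formula and returns a $P$-refutation of it. Its
running time is measured in~$N$, the size of the formula plus the size
of its smallest $P$-refutation. The system is \emph{automatizable} if
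polynomial time can be achieved~\cite{bpr}. Atserias and
M\"uller~\cite{am} proved that Resolution is not automatizable unless
$\mathrm{P}=\mathrm{NP}$.

Their theorem constrains only algorithms that must write their answer
in Resolution. It leaves room for an algorithm that succeeds quickly
on every formula with a short Resolution refutation, but certifies
unsatisfiability in some other way. Resolution is called \emph{weakly
automatizable} if some automatizable system polynomially simulates it.
Equivalently, satisfiable formulas can be told apart in polynomial
time from formulas with short Resolution refutations~\cite{pudlak,ab}.
Finding convincing evidence against this is singled out in~\cite{am}
as the main open problem.

We derive such evidence from two standard lattice problems. An
instance of $\CVP$ consists of a nonsingular $B\in\Q^{n\times n}$, a
target $t\in\Q^n$ and a rational $d>0$. It is \emph{close} if the
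Euclidean distance from~$t$ to the lattice $B\Z^n$ is at most~$d$, and
\emph{far} if this distance exceeds $100n^{3/2}d$. The task is to
distinguish the two cases. Time bounds for $\CVP$ omit a factor
polynomial in the input length.

An instance of \emph{Learning with Errors}~\cite{regev}, or $\LWE$, is
a pair $(A,b)\in\Z_q^{m\times n}\times\Z_q^m$, where
$2\le q\le n^{O(1)}$ and $m=\lfloor n\log q\rfloor+1$. We say that an
algorithm \emph{solves} $\LWE$ if, for every such modulus, it accepts
all pairs with $b=Ax+e$ and $|e_i|\le q/(8m)$ for all~$i$, and rejects
a uniformly random pair with probability at least~$1/3$. Repetition on
fresh samples brings this probability as close to~$1$ as desired.

\begin{theorem}\label{thm:main}
Let $P$ be any refutation system that polynomially simulates tree-like
Resolution, and let $0<\epsilon<1$.
\begin{enumerate}\itemsep=0pt
\item If $P$ is automatizable, then $\CVP$ is decidable in
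  deterministic time $2^{O(n^{2/3}\log n)}$.
\item If $P$ is automatizable, then $\LWE$ is solvable in time
  $2^{O(\sqrt n\log^{3/2}n)}$.
\item If $P$ is automatizable in time $N^{O((\log N)^{1-\epsilon})}$,
  then $\LWE$ is solvable in time $2^{n^{1-\epsilon/2+o(1)}}$.
\end{enumerate}
In particular, the algorithms in 1 and 2 exist if Resolution is weakly
automatizable.
\end{theorem}

To our knowledge, neither $\CVP$ nor $\LWE$ (say with $q\approx n^3$)
has a known algorithm running in time $2^{n^{1-\delta}}$ for any
$\delta>0$. Subexponential algorithms do exist in some parameter
ranges of $\LWE$ (see, e.g., \cite{lv}), and we do not need hardness
$2^{\Omega(n)}$. The exponent in statement~3 is essentially optimal,
because tree-like Resolution is automatizable in time
$N^{O(\log N)}$~\cite{bp}.

If either algorithm in statements 1 and 2 fails to exist, then
$\mathrm{Res}(2)$ has no polynomial-time feasible interpolation,
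since by~\cite{ab} that property is equivalent to the weak
automatizability of Resolution. The same assumption rules out
automating algorithms, on CNF formulas, for Cutting Planes, Resolution
over parities, Sums-of-Squares with twin variables, and Frege systems
of every depth.

Statement~1 comes from the following reduction. We write $r(G)$ for
the size of a CNF formula~$G$ and $s(G)$ for the minimum length of its
Resolution refutations, with $s(G)=\infty$ if $G$ is satisfiable.

\begin{theorem}\label{thm:reduction}
There is a deterministic algorithm that maps each instance of $\CVP$
of dimension~$n$, in time $2^{O(n^{2/3}\log n)}$, to a CNF formula~$G$
with $r(G)\le 2^{O(n^{2/3}\log n)}$ such that:
\begin{enumerate}\itemsep=0pt
\item[(a)] if the instance is far, then $G$ has a tree-like Resolution
  refutation of length at most~$r(G)$;
\item[(b)] if the instance is close, then $G$ is satisfiable.
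\end{enumerate}
\end{theorem}

The hardness assumptions behind Theorem~\ref{thm:main} are stronger
than $\mathrm{P}\ne\mathrm{NP}$. There is a reason for this: as noted
in~\cite{am}, a polynomial-time reduction from 3-SAT with the gap ``$r$
versus~$\infty$'' would give $\mathrm{NP}=\mathrm{coNP}$. So it is
natural to ask how large a \emph{finite} gap is NP-hard. The gap
obtained in~\cite{am} is $r^{1+\epsilon}$ versus
$2^{r^{1/2-\epsilon}}$, and we improve both sides.

\begin{theorem}\label{thm:gap}
For every $0<\epsilon<1$ there is a polynomial-time algorithm that
maps each 3-CNF formula~$F$ to an unsatisfiable CNF formula~$G$ such
that:
\begin{enumerate}\itemsep=0pt
\item[(a)] if $F$ is satisfiable, then $s(G)\le r(G)$;
\item[(b)] if $F$ is unsatisfiable, then $s(G)>2^{r(G)^{1-\epsilon}}$.
\end{enumerate}
\end{theorem}

\noindent Every unsatisfiable~$G$ has $s(G)<2^{r(G)+1}$, so the
exponent $1-\epsilon$ cannot be raised above~$1$.

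\paragraph{Proof idea}
Both lattice problems can be phrased as the question whether $m$
linear congruences in $n$ unknowns~$x$ can be satisfied approximately.
On the negative instances this is prevented by a combination of the
congruences, with coefficients in $\{-1,0,1\}$, whose left-hand sides
cancel and whose right-hand sides do not. We want a formula, built
without knowing the combination, in which Resolution can verify the
cancellation.

Split the congruences into about $\sqrt m$ blocks of about $\sqrt m$
each. For \emph{every} signed sum inside a block, and every truncation
of that linear form to its first $j$ unknowns, introduce variables
that hold the leading bits of its value. The clauses say that these
values are approximately additive. The formula has size about
$2^{\sqrt m}$, and an approximate solution~$x$ satisfies it.

A cancelling combination selects one signed sum in each block. Let
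$H_j$ be the total of the claimed values of the selected sums,
truncated at~$j$. Then $H_0$ is close to zero and $H_n$ is not. Binary
search finds a jump between some $H_{j-1}$ and~$H_j$. The jump
contradicts additivity, because the coefficients of~$x_j$ cancel.
Reading one $H_j$ takes only about $\sqrt m$ queries, so the refutation
also has length about $2^{\sqrt m}$.

For $\LWE$ we have $m=O(n\log n)$. For an arbitrary lattice, $m$ is
about $n$ times the logarithm of the condition number of the basis. We
first spend time $2^{O(n^{2/3}\log n)}$ on basis reduction, which
brings $m$ down to $O(n^{4/3})$.

Theorem~\ref{thm:gap} is proved separately. We lay out the alleged
refutation of~$F$ along an expander of bounded degree. The formula
that describes it then has nearly linear width complexity, and the
size-width relation gives the bound.

\paragraph{History of the problem}
Kraj\'i\v{c}ek and Pudl\'ak~\cite{kp} introduced the method of ruling
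out automatizability by proving the correctness of a cryptosystem
inside the proof system. They applied it to Extended Frege. Bonet et
al.\ extended it to $\mathrm{TC}^0$-Frege~\cite{bpr} and, under a
subexponential assumption, to Frege systems of sufficiently large
constant depth~\cite{bdgmp}. Arteche, Carenini and Gray~\cite{acg}
obtained results for these systems from $\LWE$. These are the closest
predecessors of Theorem~\ref{thm:main}, and none of them reaches
Resolution.

For weaker systems the evidence came from games~\cite{aman,hp}.
Beckmann, Pudl\'ak and Thapen~\cite{bpt} showed that weak
automatizability of Resolution puts parity games in~P. That may well
be true, as parity games have quasi-polynomial
algorithms~\cite{calude}. We know of no earlier proof that Resolution
is not weakly automatizable under a standard cryptographic or lattice
assumption.

Much more is known about automatizability proper. After the
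parameterized hardness result of Alekhnovich and Razborov~\cite{ar},
the NP-hardness theorem of~\cite{am} was extended to Cutting
Planes~\cite{gkmp}, algebraic systems~\cite{drgnprs},
$\mathrm{Res}(k)$~\cite{garlik} and depth-$d$ Frege~\cite{papa}. For
constant-depth Frege on CNF formulas, NP-hardness is still
open~\cite{adkr}. De Rezende~\cite{dr} and Carenini and de
Rezende~\cite{cdr} proved quasi-polynomial lower bounds for tree-like
systems from the Exponential Time Hypothesis, which we do not use.
These reductions rest on proof length lower bounds for specific
systems, so they do not bear on weak automatizability.

Several of our ingredients are borrowed. Shortening a sum by
tabulating its blocks is the classical way to compute parity in small
depth; it is also the idea behind the depth reduction in~\cite{bdgmp}.
Variables that summarize a block appear in~\cite{cdr}, and with blocks
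of square-root size in~\cite{cdgs}. Short dual vectors are the usual
certificates of distance from a lattice~\cite{ban,ahr}, and the
trade-off between basis quality and modulus appears in Peikert's
reduction~\cite{peikert}. Certificates of logarithmic size underlie a
cryptosystem of Applebaum, Barak and Wigderson~\cite{abw}. In learning
theory, Tiegel~\cite{tiegel} and Vardi~\cite{vardi} draw
superpolynomial lower bounds from subexponential lattice assumptions.
For Theorem~\ref{thm:gap}, the upper bound is Pudl\'ak's
argument~\cite{pudlak}, the reduction from the pigeonhole principle is
due to de Rezende et al.~\cite{drgnprs}, and expanders were placed
between the levels in~\cite{dr,cdr,cdgs}. What we add there is a
version with linearly many variables per level, and the resulting gap.

\paragraph{Outline}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:systems}
introduces linear systems with errors and treats $\LWE$.
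Section~\ref{sec:lin} defines the formula $\LIN$ and constructs its
short refutations (Lemma~\ref{lem:refute}).
Section~\ref{sec:lattices} turns arbitrary lattices into systems.
Section~\ref{sec:sref} studies the sparse formula $\SREF$ and is
independent of the three sections before it. The theorems are derived
in Section~\ref{sec:hardness}, and Section~\ref{sec:conclusions} lists
what remains open.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base~2, and $[n]=\{1,\ldots,n\}$. For a real~$y$ let
$\|y\|$ be its distance to~$\Z$. For $y$ in $\Z$ or $\Z_q$ let
$|y|_q=q\|y/q\|$. Both functions are even and subadditive. For a real
vector~$v$ we write $|v|$, $|v|_1$ and $|v|_\infty$ for its Euclidean,
$\ell_1$ and $\ell_\infty$ norms. To \emph{round} a vector or matrix is
to replace each entry by a nearest integer.

For a propositional variable~$X$ put $X^{(1)}=X$ and $X^{(0)}=\neg X$.
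The size of a clause is its number of literals, and $r(G)$ is the total
size of the clauses of~$G$. As in~\cite{am}, a \emph{Resolution
refutation} of~$G$ is a sequence of non-tautological clauses that ends
in the empty clause. Each line contains, as a subset, a clause of~$G$
or a resolvent of two earlier lines. The \emph{length} is the number of
lines and the \emph{width} is the largest size of a line. The
refutation is \emph{tree-like} if each line is used as a premise at
most once.

A \emph{decision tree for~$G$} queries variables of~$G$, never the same
one twice on a branch, so that the answers along each branch falsify a
clause of~$G$. Label each node by the clause that negates the answers
leading to it. If the tree has height~$h$, this gives a tree-like
refutation of length less than $2^{h+1}$.

To \emph{pad} a formula is to add unit clauses on distinct fresh
variables. Padding preserves satisfiability and all refutations. It
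does not decrease $s(G)$, because the fresh variables can be set to
true in any refutation.

A refutation system is sound and has a polynomial-time verifier. It
\emph{polynomially simulates} (tree-like) Resolution if every~$G$ with
a (tree-like) Resolution refutation of length~$s$ has a refutation of
size $(r(G)+s)^{O(1)}$ in the system.

\section{Linear systems with errors}\label{sec:systems}

A \emph{system}~$\Sigma$ with modulus $q\ge2$ and $n$ unknowns is a
list of \emph{rows}
\[
(a_i,b_i,\delta_i)\in\Z_q^n\times\Z_q\times\N,\qquad i\in[m].
\]
A \emph{solution} is a vector $x\in\Z^n$ with
$|\ip{a_i}{x}-b_i|_q\le\delta_i$ for all $i\in[m]$. An
\emph{obstruction} is a vector $w\in\Z^m$ such that
\begin{itemize}\itemsep=0pt
\item[(O1)] $\sum_i w_ia_i=0$ in $\Z_q^n$;
\item[(O2)] $\big|\sum_i w_ib_i\big|_q\ge\sum_i|w_i|\delta_i+q/10$.
\end{itemize}
An obstruction is \emph{small} if its entries lie in $\{-1,0,1\}$. By
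subadditivity, no system has both a solution and an obstruction.

Our first example comes from $\LWE$. For an instance $(A,b)$ let
$\Sigma(A,b)$ be the system in which $a_i$ is the $i$-th row of~$A$,
$b_i$ is the $i$-th entry of~$b$, and
$\delta_i=\lfloor q/(8m)\rfloor$.

\begin{lemma}\label{lem:lwe}
If $b=Ax+e$ with all $|e_i|\le q/(8m)$, then $\Sigma(A,b)$ has a
solution. For every~$A$ and uniformly random~$b$, it has a small
obstruction with probability at least~$1/3$.
\end{lemma}

\begin{proof}
In the first case $x$ is a solution. For the second, note that
$2^m>q^n$, so two distinct sets of rows of~$A$ have the same sum. The
difference of their indicator vectors is a nonzero $w\in\{-1,0,1\}^m$
that satisfies (O1) and depends only on~$A$. Since some entry of~$w$ is
$\pm1$, the residue $\ip{w}{b}$ is uniform in~$\Z_q$. The interval
$[q/4,3q/4]$ contains at least $\lfloor q/2\rfloor\ge q/3$ integers. So
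with probability at least $1/3$ we have
$|\ip{w}{b}|_q\ge q/4\ge q/8+q/10$, which gives~(O2).
\end{proof}

Obstructions can be made small at the price of more rows. Let
$\Sigma^{\beta}$ be obtained from~$\Sigma$ by replacing each row
$(a,b,\delta)$ with the $\beta$ rows $(2^ka,2^kb,2^k\delta)$ for
$0\le k<\beta$.

\begin{lemma}\label{lem:binary}
Every solution of $\Sigma$ is a solution of $\Sigma^\beta$. If $\Sigma$
has an obstruction~$w$ with $|w|_\infty<2^\beta$, then $\Sigma^\beta$
has a small obstruction.
\end{lemma}

\begin{proof}
The first statement follows from $|2^ky|_q\le2^k|y|_q$. For the second,
give the $k$-th copy of row~$i$ the coefficient $\mathrm{sign}(w_i)$
times the $k$-th binary digit of~$|w_i|$. The three sums in (O1) and
(O2) keep their values.
\end{proof}

\section{The formula LIN}\label{sec:lin}

Fix a system~$\Sigma$ with $m\ge n\ge2$, and put
\[
k:=\lceil\sqrt m\log m\rceil,\qquad \ell:=\lceil m/k\rceil .
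\]
Partition $[m]$ into \emph{blocks} $I_1,\ldots,I_\ell$ of size at
most~$k$. Let $M$ be the least power of two with $M\ge100n\ell$, and
let
\[
h:=\ell\,(\lceil\log n\rceil+4)\log M .
\]
Since $\ell\le\sqrt m/\log m+1$ and $\log M=O(\log m)$, we have
$h=O(\sqrt m\log m)$.

A \emph{block sum} is a vector $\sum_{i\in I_g}w_ia_i$ with
$g\in[\ell]$ and $w\in\{-1,0,1\}^{I_g}$. For $u\in\Z_q^n$ and
$0\le j\le n$, let $u^j$ agree with~$u$ in the first $j$ coordinates
and be zero elsewhere. Let $S\subseteq\Z_q^n$ consist of
\begin{itemize}\itemsep=0pt
\item all vectors $u^j$, where $u$ is a block sum and $0\le j\le n$;
\item all vectors with at most one nonzero coordinate.
\end{itemize}
Then $0\in S$ and $|S|\le\ell(n+1)3^k+nq$.

For each $u\in S$ the formula $\LIN(\Sigma)$ has $\log M$ variables.
They encode in binary a number
$Y[u]\in\{0,1/M,\ldots,(M-1)/M\}$, intended to approximate
$\ip{u}{x}/q$ modulo~1. There are two kinds of constraints.
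\begin{itemize}
\item[(L1)] For all $u,v\in S$ with $u+v\in S$:
\[
\big\|Y[u]+Y[v]-Y[u+v]\big\|\le 2/M .
\]
\item[(L2)] For all $g\in[\ell]$ and $w\in\{-1,0,1\}^{I_g}$:
\[
\Big\|Y\Big[\sum_{i\in I_g}w_ia_i\Big]-\frac1q\sum_{i\in I_g}w_ib_i\Big\|
\le\frac1q\sum_{i\in I_g}|w_i|\delta_i+\frac1M .
\]
\end{itemize}
Each constraint involves at most $3\log M$ variables. For each
assignment to these variables that violates it, we include the clause
that excludes this assignment. Finally we pad with $2^{h+1}$ unit
clauses. There are at most $|S|^2+\ell3^k$ constraints, each with at
most $M^3$ clauses, so
\begin{equation}\label{eq:size}
2^{h+1}\le r(\LIN(\Sigma))\le q^2\cdot2^{O(\sqrt m\log m)} .
\end{equation}
The formula can be written down in time polynomial in this upper bound
and the length of~$\Sigma$.

\begin{lemma}\label{lem:sat}
If $\Sigma$ has a solution, then $\LIN(\Sigma)$ is satisfiable.
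\end{lemma}

\begin{proof}
Given a solution~$x$, choose each $Y[u]$ with
$\|Y[u]-\ip{u}{x}/q\|\le1/(2M)$. The map $u\mapsto\ip{u}{x}/q$ is
additive modulo~1, so the left side of (L1) is at most $3/(2M)$. The
left side of (L2) is at most
\[
\frac1{2M}+\frac1q\sum_{i\in I_g}|w_i|\cdot|\ip{a_i}{x}-b_i|_q ,
\]
which is within the required bound. Set the padding variables to true.
\end{proof}

\begin{lemma}\label{lem:refute}
If $\Sigma$ has a small obstruction, then there is a decision tree of
height at most~$h$ for $\LIN(\Sigma)$. Hence $\LIN(\Sigma)$ has a
tree-like Resolution refutation of length at most $r(\LIN(\Sigma))$.
\end{lemma}

\begin{proof}
Fix a small obstruction~$w$ and let $u_g:=\sum_{i\in I_g}w_ia_i$. By
(O1), $u_1+\cdots+u_\ell=0$. Put $\theta:=4\ell/M$ and, for
$0\le j\le n$,
\[
H_j:=\sum_{g=1}^{\ell}Y[u_g^j].
\]
Call $j$ \emph{low} if $\|H_j\|\le(j+1)\theta$. To \emph{read} a number
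$Y[u]$ is to query those of its variables that have not been queried
before. The tree works in three stages and stops as soon as the
numbers it has read violate a constraint.

\medskip\noindent\emph{Stage 1.} Read $Y[0]$ and
$Y[u_1],\ldots,Y[u_\ell]$. This determines $H_0=\ell\,Y[0]$ and $H_n$.
Suppose no constraint is violated. Then (L1) with $u=v=0$ gives
$\|H_0\|\le2\ell/M$, so $0$ is low. Summing (L2) over the blocks, with
the restrictions of~$w$ as coefficients, gives
\[
\Big\|H_n-\frac1q\sum_{i\in[m]}w_ib_i\Big\|
\le\frac1q\sum_{i\in[m]}|w_i|\delta_i+\frac{\ell}{M}.
\]
By (O2), $\|H_n\|\ge1/10-\ell/M$. On the other hand,
\[
(n+1)\theta+\frac\ell M=\frac{(4n+5)\ell}{M}\le\frac9{100}.
\]
So $n$ is not low.

\medskip\noindent\emph{Stage 2.} Whether $j$ is low is determined by
the $\ell$ numbers $Y[u_g^j]$. Maintain an interval whose left end is
low and whose right end is not, and halve it repeatedly. After at most
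$\lceil\log n\rceil$ tests we have a $j\in[n]$ such that $j-1$ is low
and $j$ is not. The summands of both $H_{j-1}$ and $H_j$ have been
read, and
\begin{equation}\label{eq:jump}
\|H_j-H_{j-1}\|\ge\|H_j\|-\|H_{j-1}\|>\theta .
\end{equation}

\noindent\emph{Stage 3.} Let $v_g:=u_g^j-u_g^{j-1}$ and
$p_g:=v_1+\cdots+v_g$, with $p_0:=0$. These vectors vanish outside
coordinate~$j$, so they belong to~$S$. Read $Y[v_g]$ and $Y[p_g]$ for
all $g\in[\ell]$. By (O1) we have $p_\ell=0=p_0$, and therefore
\[
H_j-H_{j-1}
=\sum_{g=1}^{\ell}\big(Y[p_{g-1}]+Y[v_g]-Y[p_g]\big)
-\sum_{g=1}^{\ell}\big(Y[u_g^{j-1}]+Y[v_g]-Y[u_g^j]\big).
\]
Each of the $2\ell$ summands is the expression bounded in an instance
of (L1), and all its variables have been queried. By~\eqref{eq:jump},
one of them is at distance more than $\theta/(2\ell)=2/M$ from~$\Z$.
That constraint is violated, so the answers falsify one of its clauses.

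\medskip
The three stages read at most $(\ell+1)+\ell\lceil\log n\rceil+2\ell$
numbers of $\log M$ bits each. So the height is at most~$h$. The last
statement follows from the first inequality in~\eqref{eq:size}.
\end{proof}

\section{Lattices as systems}\label{sec:lattices}

Throughout this section $n\ge2$. The \emph{dual} of a full-rank lattice
$L\subseteq\R^n$ is
$L^*=\{z\in\R^n:\ip{z}{v}\in\Z\text{ for all }v\in L\}$. We write
$b_1^*,\ldots,b_n^*$ for the Gram--Schmidt vectors of a basis
$b_1,\ldots,b_n$. A matrix is \emph{unitriangular} if it is upper
triangular with ones on the diagonal.

We use three published results. The first is the bound of Bennett,
Dadush and Stephens-Davidowitz~\cite[Section~2]{bds} for the slide
reduction of Gama and Nguyen~\cite{gn}, run with the deterministic
shortest vector algorithm of~\cite{mv}.

\begin{fact}\label{fact:slide}
Given a rational basis of a lattice of dimension~$n$ and an integer~$k$
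with $\log n\le k\le n$, one can compute a basis of the same lattice
with $|b_i^*|\le k^{O(n/k+\log k)}|b_j^*|$ for all $i\le j$. The time
is $2^{O(k)}$ times a polynomial in the input length.
\end{fact}

\begin{fact}[Seysen~\cite{seysen}; see also~\cite{bds}]\label{fact:seysen}
Given a rational unitriangular matrix~$U$ of dimension at most~$n$, one
can compute in polynomial time an integer unitriangular matrix~$T$ such
that all entries of $UT$ and $(UT)^{-1}$ have absolute value at most
$n^{O(\log n)}$.
\end{fact}

For a countable $A\subseteq\R^n$ let
$\rho(A):=\sum_{y\in A}e^{-\pi|y|^2}$. The third result is the case
$c=1$ of \cite[Lemma~1.5]{ban}; note that $\sqrt{2\pi e}\,e^{-\pi}<1/5$.

\begin{fact}[Banaszczyk]\label{fact:ban}
For every full-rank lattice $L\subseteq\R^n$ and every $t\in\R^n$,
\[
\rho\big(\{y\in L-t:|y|>\sqrt n\}\big)\le2\cdot5^{-n}\rho(L).
\]
\end{fact}

It has the following well-known consequence (cf.~\cite{ban,ahr}).

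\begin{lemma}\label{lem:dual}
If $\dist(t,L)>\Gamma>0$, then some $z\in L^*$ satisfies
$|z|\le n/\Gamma$ and $\|\ip{z}{t}\|\ge1/5$.
\end{lemma}

\begin{proof}
By scaling we may assume $\Gamma=\sqrt n$. Poisson summation gives
\[
\frac{\rho(L-t)}{\rho(L)}
=\sum_{z\in L^*}\frac{e^{-\pi|z|^2}}{\rho(L^*)}\cos(2\pi\ip{z}{t}).
\]
By Fact~\ref{fact:ban} and $n\ge2$, the left side is at most $0.08$. By
the same fact, the vectors with $|z|>\sqrt n$ carry at most $0.08$ of
the total weight~$1$ on the right. If every other $z$ had
$\|\ip{z}{t}\|<1/5$, its cosine would exceed~$0.3$. The right side
would then be at least $0.3\cdot0.92-0.08>0.08$.
\end{proof}

We now make the instance well conditioned. Coordinates whose
Gram--Schmidt vectors are very long or very short compared with~$d$ are
removed by nearest-plane rounding, and Fact~\ref{fact:slide} controls
the others.

\begin{lemma}\label{lem:condition}
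There is a deterministic algorithm that, given an instance $(B,t,d)$ of
$\CVP$, runs in time $2^{O(n^{2/3}\log n)}$ and either reports
correctly that the instance is not close, or outputs an invertible
$R\in\Q^{n\times n}$, a vector $\tau\in R\,[0,1)^n$ and a positive
integer $K\le2^{O(n^{1/3})}$ such that:
\begin{enumerate}\itemsep=0pt
\item[(i)] all entries of $R$ and $R^{-1}$ have absolute value at
  most~$K$;
\item[(ii)] if the instance is close, then $\dist(\tau,R\Z^n)\le1$;
\item[(iii)] if the instance is far, then
  $\dist(\tau,R\Z^n)>40n^{3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Fact~\ref{fact:slide} with
$k=\min\{n,\lceil n^{2/3}\log n\rceil\}$, and call the new basis $B$
again. The numbers $D_i:=|b_i^*|/d$ have rational squares and satisfy
\begin{equation}\label{eq:decay}
D_i\le\eta D_j\quad\text{for all }i\le j,\qquad
\text{where }\eta=2^{O(n^{1/3})}.
\end{equation}
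Write $b_j=\sum_iU_{ij}b_i^*$ and $t=\sum_iy_ib_i^*$. Then $U$ is
rational and unitriangular, $y$ is rational, and for $x\in\Z^n$,
\[
|Bx-t|^2/d^2=\sum_{i=1}^nf_i(x),\qquad
f_i(x):=D_i^2\big((Ux)_i-y_i\big)^2 .
\]
Note that $f_i$ depends only on $x_i,\ldots,x_n$.

Let $\lambda\ge0$ be largest such that $D_1,\ldots,D_\lambda\le1$. Let
$\mu$ be the largest index with $D_\mu\le2$, or $0$ if there is none.
Then $\lambda\le\mu$. Put $J:=\{\lambda+1,\ldots,\mu\}$. For $i\in J$,
comparing $D_i$ with $D_{\lambda+1}>1$ and with $D_\mu\le2$
in~\eqref{eq:decay} gives
\begin{equation}\label{eq:middle}
1/\eta\le D_i\le2\eta .
\end{equation}

For $i=n,n-1,\ldots,\mu+1$ in turn, choose an integer $\hat x_i$ that
minimizes~$f_i$, given the values already chosen. Suppose
$|Bx-t|\le d$. For $i>\mu$ we have $f_i(x)\le1$ and $D_i>2$, hence
$|(Ux)_i-y_i|<1/2$. By downward induction, $x_i=\hat x_i$ for all
$i>\mu$. So if $\sum_{i>\mu}f_i(\hat x)>1$ we may report that the
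instance is not close. Assume from now on that this sum is at most~$1$.

Fix $x_i=\hat x_i$ for $i>\mu$. The terms with $i\in J$ then add up to
a function of $x_J\in\Z^J$, namely
\[
f(x_J)=\sum_{i\in J}D_i^2\big((U_Jx_J)_i-y_i'\big)^2,\qquad
y_i':=y_i-\sum_{j>\mu}U_{ij}\hat x_j ,
\]
where $U_J$ is the $J\times J$ submatrix of~$U$. If the instance is
close, then $\min f\le1$ by the previous paragraph. Suppose it is far.
Given any $x_J$, choose $x_\lambda,\ldots,x_1$ in turn so that
$f_i\le1/4$ for all $i\le\lambda$. This shows
$f(x_J)+1+n/4>10^4n^3$, and so $\min f>6400n^3$.

Let $\Omega$ be the diagonal matrix whose entry at $i\in J$ is the
power of two in $(D_i/2,D_i]$. Take $T$ from Fact~\ref{fact:seysen} for
$U_J$, and set $R_0:=\Omega U_JT$ and $\tau_0:=\Omega y'$. The
matrix~$T$ permutes~$\Z^J$, and for all $x\in\Z^J$,
\[
f(Tx)/4\le|R_0x-\tau_0|^2\le f(Tx).
\]
So the distance from $\tau_0$ to $R_0\Z^J$ obeys the bounds in (ii)
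and~(iii). By~\eqref{eq:middle}, the entries of $R_0$ and $R_0^{-1}$
are bounded by $2\eta\,n^{O(\log n)}=2^{O(n^{1/3})}$.

Extend $R_0$ by an identity block, and $\tau_0$ by zeros, to
dimension~$n$; this also covers the case $J=\emptyset$. Call the
matrix~$R$, and subtract a vector of $R\Z^n$ from the target to obtain
$\tau\in R\,[0,1)^n$. Neither step changes the distance. Let $K$ be the
least integer that satisfies~(i).
\end{proof}

Given such $R$, $\tau$ and $K$, put
\[
X:=2nK,\qquad\Lambda:=80n^4K^2,\qquad q:=\Lambda^2 .
\]
Let $R'$ and $\tau'$ be obtained by rounding $\Lambda R$ and
$\Lambda\tau$. Write $R'_i$ for the $i$-th row of~$R'$ and $e_j$ for
the $j$-th unit vector. The system $\Sigma(R,\tau)$ has modulus~$q$ and
the $2n$ rows
\[
(R'_i,\ \tau'_i,\ 2\Lambda)\quad\text{for }i\in[n],\qquad\qquad
(e_j,\ 0,\ X)\quad\text{for }j\in[n].
\]

\begin{lemma}\label{lem:system}
If $\dist(\tau,R\Z^n)\le1$, then $\Sigma(R,\tau)$ has a solution. If
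$\dist(\tau,R\Z^n)>40n^{3/2}$, then it has an obstruction with all
entries less than~$q$ in absolute value.
\end{lemma}

\begin{proof}
Suppose $x\in\Z^n$ and $|Rx-\tau|\le1$. From
$x=R^{-1}\tau+R^{-1}(Rx-\tau)$ we get $|x|_\infty\le1+nK\le X$. Hence
\[
|\ip{R'_i}{x}-\tau'_i|\le\Lambda+nX/2+1/2\le2\Lambda ,
\]
and $x$ is a solution.

Now suppose the distance exceeds $40n^{3/2}$. Lemma~\ref{lem:dual}
gives $z\in(R\Z^n)^*$ with $\|\ip{z}{\tau}\|\ge1/5$ and
$|z|_1\le\sqrt n\,|z|\le1/40$. Round $\Lambda z$ to $w\in\Z^n$. Then
\[
|w|_1\le\Lambda/40+n/2\le\Lambda .
\]
Put $E:=\Lambda n^2K$. If $c\in\R^n$ has $|c|_\infty\le nK$, and $c'$
is obtained by rounding $\Lambda c$, then
\begin{equation}\label{eq:round}
\begin{split}
|\ip{w}{c'}-q\ip{z}{c}|
&\le|\ip{w}{c'-\Lambda c}|+\Lambda\,|\ip{w-\Lambda z}{c}|\\
&\le\Lambda/2+\Lambda n^2K/2\ \le\ E .
\end{split}
\end{equation}
This applies to $\tau$ and to the columns $c_1,\ldots,c_n$ of~$R$.

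Since $z$ lies in the dual lattice, each $\ip{z}{c_j}$ is an integer.
So $w'_j:=q\ip{z}{c_j}-\ip{w}{c'_j}$ is an integer, and $|w'_j|\le E$
by~\eqref{eq:round}. We claim that $(w,w')$ is an obstruction. Its
entries are at most $E<q$ in absolute value.

The $j$-th coordinate of the sum in (O1) is
$\ip{w}{c'_j}+w'_j=q\ip{z}{c_j}$, which is $0$ modulo~$q$. The left
side of (O2) is $|\ip{w}{\tau'}|_q$, which is at least $q/5-E$
by~\eqref{eq:round}. The right side of (O2) is
\[
2\Lambda|w|_1+X|w'|_1+q/10\le q/20+n\Lambda+nXE+q/10 .
\]
So (O2) follows from
\[
E+n\Lambda+nXE=\Lambda(n^2K+n+2n^4K^2)\le4n^4K^2\Lambda=q/20 .\qedhere
\]
\end{proof}

\section{The sparse formula SREF}\label{sec:sref}

We turn to Theorem~\ref{thm:gap}. In a bipartite graph, a \emph{unique
neighbour} of a set~$U$ of left vertices is a right vertex adjacent to
exactly one member of~$U$.

\begin{lemma}\label{lem:expander}
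There are constants $\Delta$ and $\kappa>0$ such that, for every
sufficiently large power of two~$W$, one can construct in time
$W^{O(1)}$ a bipartite graph with left side $[W]\times\{0,1\}$, right
side $[W]$ and all degrees at most~$\Delta$, in which every left
set~$U$ with $|U|\le\kappa W$ has at least $|U|/2$ unique neighbours.
\end{lemma}

\begin{proof}
Capalbo et al.~\cite{crvw} construct, in polynomial time, a multigraph
with $2W$ left vertices, $W/2$ right vertices and constant left
degree~$\Delta_0$, in which every left set~$U$ of size at most
$\kappa W$ has at least $\frac34\Delta_0|U|$ neighbours. Counting edges
shows that at least $\Delta_0|U|/2$ of these neighbours receive exactly
one edge from~$U$.

Split each right vertex into as few vertices as possible of degree at
most $\Delta:=4\Delta_0$. This leaves at most
$W/2+2W\Delta_0/\Delta=W$ right vertices. Add isolated vertices to
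reach~$W$, and merge parallel edges. The unique neighbours counted
above survive these steps.
\end{proof}

Fix this graph, and write $N(u,b)$ for the set of neighbours of
$(u,b)$. Let $F$ be a 3-CNF with variables $X_1,\ldots,X_n$ and clauses
$C_1,\ldots,C_m$, so $m=O(n^3)$. The formula $\SREF(F,W)$ describes a
branching program with levels $0,\ldots,n$ and $W$ nodes per level.
Each node on level~$i$ carries an assignment to $X_1,\ldots,X_i$, and
each assignment on the last level falsifies a clause of~$F$. The
variables are:
\begin{itemize}\itemsep=0pt
\item $E[u,b,v]$ for $v\in N(u,b)$, saying that on every level the
  answer~$b$ leads from node~$u$ to node~$v$ of the next level;
\item $D[i,v,j]$ for $1\le j\le i\le n$ and $v\in[W]$, the value
  of~$X_j$ at node~$v$ of level~$i$;
\item $I[v,k]$ for $v\in[W]$ and $k\in[m]$, saying that node~$v$ of
  level~$n$ falsifies~$C_k$.
\end{itemize}
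The clauses are the following, for all $u,v\in[W]$ and
$b,c\in\{0,1\}$, with $v\in N(u,b)$ in (B2) and~(B3):
\[
\begin{array}{lll}
\text{(B1)}&\bigvee_{v'\in N(u,b)}E[u,b,v'],\\[3pt]
\text{(B2)}&\neg E[u,b,v]\vee D[i,v,i]^{(b)}&\text{for }i\in[n],\\[3pt]
\text{(B3)}&\neg E[u,b,v]\vee D[i-1,u,j]^{(1-c)}\vee D[i,v,j]^{(c)}
 &\text{for }1\le j<i\le n,\\[3pt]
\text{(B4)}&\bigvee_{k\in[m]}I[v,k],\\[3pt]
\text{(B5)}&\neg I[v,k]\vee D[n,v,j]^{(1-c)}
 &\text{for }X_j^{(c)}\in C_k .
\end{array}
\]
The formula has size $O(Wn^3)$, and its clauses have size $O(n^3)$. By
induction on~$i$, clauses (B1)--(B3) force every string in $\{0,1\}^i$
to be carried by some node of level~$i$. So the formula is
unsatisfiable whenever $W<2^n$.

The lower bound uses three standard results. Let $\PHP$ be the
pigeonhole formula of our graph. It consists of the clauses (B1) and
all clauses $\neg E[u,b,v]\vee\neg E[u',b',v]$ with
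$(u,b)\ne(u',b')$.

\begin{fact}[Ben-Sasson and Wigderson~\cite{bw}]\label{fact:php}
If every left set~$U$ of size at most~$a$ has at least $e|U|$ unique
neighbours, where $e>0$ is constant, then every Resolution refutation
of the pigeonhole formula of the graph has width $\Omega(a)$.
\end{fact}

\begin{fact}[Atserias and Dalmau~\cite{ad}]\label{fact:ad}
If a CNF has clauses of size at most~$h$ and no Resolution refutation
of width at most~$h$, then there is a nonempty family $\mathcal H$ of
partial assignments such that:
\begin{itemize}\itemsep=0pt
\item[(H1)] no member of $\mathcal H$ falsifies a clause of the CNF;
\item[(H2)] every subassignment of a member is a member;
\item[(H3)] every member of size at most~$h$ can be extended, within
  $\mathcal H$, to any one further variable.
\end{itemize}
\end{fact}

\begin{fact}[Ben-Sasson and Wigderson~\cite{bw}]\label{fact:bw}
If a CNF~$G$ has $V$ variables and clauses of size at most~$k_0$, and
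all its refutations have width at least $k\ge k_0$, then
$s(G)\ge2^{\Omega((k-k_0)^2/V)}$.
\end{fact}

\begin{lemma}\label{lem:lower}
If $n$ is sufficiently large, $W\ge n^5$ and $F$ is unsatisfiable, then
$s(\SREF(F,W))\ge2^{\Omega(W/n^5)}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:expander} and Facts~\ref{fact:php}
and~\ref{fact:ad}, there is a family $\mathcal H$ for $\PHP$ with
$h=\Omega(W)$.

We compute values for all variables of $\SREF(F,W)$ from a total
assignment to the $E$-variables. The \emph{parent} of $v\in[W]$ is the
least $(u,b)$ with $E[u,b,v]=1$, or $(1,0)$ if there is none. Define
strings $\sigma(i,v)\in\{0,1\}^i$ as follows: $\sigma(0,v)$ is empty,
and $\sigma(i,v):=\sigma(i-1,u)\,b$, where $(u,b)$ is the parent
of~$v$. Give $D[i,v,j]$ the value of the $j$-th bit of $\sigma(i,v)$.
Make $I[v,k]$ true exactly if $\sigma(n,v)$ falsifies~$C_k$.

Each of these values is computed by a decision tree of height at most
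$\Delta n$. The tree queries all edges into~$v$, moves to the parent,
and repeats. The tree of an $E$-variable just queries that variable.
Say that a partial assignment~$\xi$ to the $E$-variables \emph{rejects}
a clause if $\xi$ contains a full branch of the tree of each variable
in the clause, and the resulting values falsify the clause.

\begin{claim}\label{cl:axioms}
No $\xi\in\mathcal H$ rejects a clause of $\SREF(F,W)$.
\end{claim}

\begin{proof}
For (B1) this is (H1). The computed values always satisfy (B5), and
they always satisfy (B4) because $F$ is unsatisfiable. Suppose $\xi$
rejects a clause of type (B2) or~(B3). Then $\xi$ sets $E[u,b,v]$
to~$1$. It also assigns all edges into~$v$, since it contains a branch
of the tree of a variable $D[i,v,j]$. By (H1) all the other edges
into~$v$ get~$0$. So under every total extension of~$\xi$ the parent
of~$v$ is $(u,b)$, and $\sigma(i,v)=\sigma(i-1,u)\,b$. But then the
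computed values satisfy the clause.
\end{proof}

Suppose $\SREF(F,W)$ has a refutation of width~$k$ with
$(k+1)\Delta n\le h$. The empty assignment is in $\mathcal H$ and
rejects the last line. Let $C$ be the first line rejected by some
$\xi\in\mathcal H$. By (H2) we may assume $|\xi|\le k\Delta n$. By
Claim~\ref{cl:axioms}, $C$ contains no clause of the formula, so it
contains the resolvent of two earlier lines on some variable~$Z$. Use
(H3) at most $\Delta n$ times to extend~$\xi$ along the tree of~$Z$.
The extension is in $\mathcal H$ and rejects one of the two earlier
lines, contrary to the choice of~$C$.

Hence every refutation has width $\Omega(W/n)$. This dominates the
clause size $O(n^3)$, and there are $O(Wn^3)$ variables.
Fact~\ref{fact:bw} gives the lemma.
\end{proof}

\begin{lemma}\label{lem:upper}
If $F$ is satisfiable, then $s(\SREF(F,W))=O(Wn^3)$.
\end{lemma}

\begin{proof}
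Let $\alpha\in\{0,1\}^n$ satisfy~$F$. For $i=n,n-1,\ldots,0$ and all
$v\in[W]$ we derive
\[
T(i,v):=\bigvee_{j\in[i]}D[i,v,j]^{(1-\alpha_j)} .
\]
Since $T(0,v)$ is empty, this yields a refutation.

Each $C_k$ contains a literal $X_j^{(\alpha_j)}$. The corresponding
clause (B5) is $\neg I[v,k]\vee D[n,v,j]^{(1-\alpha_j)}$. Resolving
these $m$ clauses with (B4) gives a subclause of $T(n,v)$.

Suppose all $T(i,v)$ have been derived for some $i\ge1$, and let
$u\in[W]$. For each $v\in N(u,\alpha_i)$, resolve $T(i,v)$ with (B2)
for $b=\alpha_i$. Then, for each $j<i$, resolve with (B3) for
$b=\alpha_i$ and $c=\alpha_j$. The result is
$\neg E[u,\alpha_i,v]\vee T(i-1,u)$. Resolving these clauses with (B1)
gives $T(i-1,u)$.

Level~$n$ takes $O(Wm)$ lines, and each other level takes
$O(W\Delta n)$ lines.
\end{proof}

\section{Proofs of the hardness results}\label{sec:hardness}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
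Instances of dimension~$1$ can be decided directly, so let $n\ge2$. Run
the algorithm of Lemma~\ref{lem:condition}. If it reports that the
instance is not close, output $Z\wedge\neg Z\wedge Z'$ for two
variables $Z$ and~$Z'$. This formula has size~$3$ and a tree-like
refutation of length~$3$.

Otherwise form $\Sigma(R,\tau)$. Its modulus $q=(80n^4K^2)^2$ satisfies
$\beta:=\lceil\log q\rceil=O(n^{1/3})$. Output
\[
G:=\LIN\big(\Sigma(R,\tau)^\beta\big).
\]
The system $\Sigma(R,\tau)^\beta$ has $m=2n\beta=O(n^{4/3})$ rows.
By~\eqref{eq:size}, the size of~$G$ and the time to compute it are
$2^{O(n^{2/3}\log n)}$.

If the instance is far, Lemmas~\ref{lem:condition}, \ref{lem:system}
and~\ref{lem:binary} give a small obstruction, and (a) follows from
Lemma~\ref{lem:refute}. If it is close, the same three lemmas give a
solution, and (b) follows from Lemma~\ref{lem:sat}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
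Suppose $P$ is automatizable in time $2^{O((\log N)^c)}$ for some
$c\ge1$. Consider the following test on a formula~$G$ of size~$r$. Run
the automating algorithm for $2^{C(\log r)^c}$ steps, where $C$ is a
large constant. Answer ``refutable'' if it has produced a valid
$P$-refutation of~$G$, and ``satisfiable'' otherwise. The test runs in
time $2^{O((\log r)^c)}$.

By soundness, the test is correct on satisfiable formulas. If $G$ has a
tree-like Resolution refutation of length at most~$r$, then it has a
$P$-refutation of size $r^{O(1)}$. Thus $N\le r^{O(1)}$, and the test
answers ``refutable''.

Statement~1 follows by applying the test, with $c=1$, to the formula of
Theorem~\ref{thm:reduction}.

For an instance $(A,b)$ of $\LWE$, apply the test to
$\LIN(\Sigma(A,b))$ and accept if the answer is ``satisfiable''. By
Lemmas~\ref{lem:lwe}, \ref{lem:sat} and~\ref{lem:refute}, this solves
$\LWE$. Here $n\le m=O(n\log n)$ and $q\le n^{O(1)}$,
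so~\eqref{eq:size} gives $\log r=O(\sqrt n\log^{3/2}n)$. The total time
is therefore $2^{O((\sqrt n\log^{3/2}n)^c)}$. Taking $c=1$ gives
statement~2, and taking $c=2-\epsilon$ gives statement~3.

Finally, a system that polynomially simulates Resolution also
polynomially simulates tree-like Resolution. This gives the last
sentence of the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By adding unused variables we may assume that the number~$n$ of
variables of~$F$ is large. Put $a:=\lceil9/\epsilon\rceil$, and let $W$
be the power of two in $[n^a,2n^a)$. Let $G$ be $\SREF(F,W)$ padded
with $CWn^3$ unit clauses, where $C$ is an integer at least as large as
the constant in Lemma~\ref{lem:upper}. Then $G$ is computable in
polynomial time, and it is unsatisfiable because $W<2^n$.

Statement (a) follows from Lemma~\ref{lem:upper} and the padding. For
(b), we have $r(G)=O(n^{a+3})$ and $(a+3)(1-\epsilon)\le a-6$. So
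$r(G)^{1-\epsilon}=O(n^{a-6})$, whereas Lemma~\ref{lem:lower} gives
$\log s(G)=\Omega(n^{a-5})$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusions}

Known reductions carry Theorem~\ref{thm:main} over to other lattice
problems. Approximating the length of a shortest vector reduces to the
closest vector problem with the same dimension and factor~\cite{gmss},
so statement~1 holds for that problem too. Statement~2 covers a prime
modulus $q\approx n^3$ with Gaussian errors of relative width $n^{-2}$.
Through Regev's reduction~\cite{regev}, weak automatizability of
Resolution therefore gives quantum algorithms that approximate the
shortest vector length and the shortest independent vectors within
$\tilde O(n^3)$, in time $2^{\tilde O(\sqrt n)}$.

Our method has a definite limit. The refutations of $\LIN$ are
tree-like, so the formulas we use can be told from satisfiable ones in
quasi-polynomial time. We have not ruled out that general Resolution is
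weakly automatizable in quasi-polynomial time. Doing so would need
refutations that make essential use of wide clauses, as those of
$\SREF$ do.

We would also like to know whether the assumptions can be weakened. Does
Theorem~\ref{thm:reduction} hold with $n^{1/2}$ in place of $n^{2/3}$?
The loss comes only from the basis reduction in
Lemma~\ref{lem:condition}. And does the failure of weak
automatizability already follow from superpolynomial hardness of
$\LWE$, or of some other standard problem?

\end{document}
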